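\documentclass[12pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\si}{\sigma}
\newcommand{\ka}{\kappa}
\newcommand{\om}{\omega}
\newcommand{\De}{\Delta}
\newcommand{\bnu}{\boldsymbol{\nu}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\Fr}{\operatorname{Fr}}
\renewcommand{\Re}{\operatorname{Re}}
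\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Hecke algebras, bosons and total positivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the indecomposable characters of the infinite Hecke algebra of type $A$ at a complex root of unity of any order $e\geq2$. They depend on $e-1$ decreasing sequences, which replace the two sequences of Thoma's theorem. We also prove the analogue of the Edrei--Thoma theorem for the simple characters of quantum general linear groups. Both results come from the action of Schur functions in the bosons on asymptotic vectors of the Fock space.
\end{abstract}

\maketitle

\section{Introduction}

Many classification problems of asymptotic representation theory reduce to one question: given a basis of an algebra of symmetric functions, which homomorphisms to $\R$ are nonnegative on it? For the Schur functions, the answer is the theorem of Edrei and Thoma on totally positive sequences \cite{ASW,Edrei,Thoma}. It describes
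\begin{itemize}
\item the indecomposable characters of the infinite symmetric group \cite{Thoma},
\item those of the infinite Hecke algebra $\cH_\infty(q)$ for $q>0$ \cite{VK},
\item the minimal boundary of the Young graph, which is the branching graph in both cases.
\end{itemize}
The question has since been answered for the Schur $Q$-functions \cite{Nazarov}, the Jack functions \cite{KOO}, the Macdonald functions \cite{Matveev} and the $k$-Schur functions \cite{LeTa}. Each of these bases has an explicit Pieri rule.

When $q$ is a root of unity of order $e$, the Hecke algebras are no longer semisimple. The Schur functions give way to the canonical bases of the Fock space \cite{LLT,Ariki,LT,VV}, whose coefficients are affine Kazhdan--Lusztig polynomials, and no closed formula is known for the branching multiplicities. Wenzl \cite{Wenzl} constructed $e-1$ positive Markov traces in this setting, and Moore \cite{Moore} classified the extremal traces of the Temperley--Lieb quotient. As far as we know, the characters of the whole algebra have not been determined for any $e$.

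We settle two problems. The first is to find the power series $F$ for which $\prod_iF(x_i)$ is a nonnegative combination of simple characters of quantum $GL_N$ for every $N$. For generic $q$, this is the definition of total positivity. At a root of unity, we show that these series are exactly
$$
F(z)=\exp(\ga z)\,K(z^e)\prod_{m=1}^{e-1}\prod_{r\geq1}\prod_{j=1}^m\bigl(1+\eta^{m+1-2j}\al_{m,r}z\bigr),\qquad \eta=\exp(\pi\sqrt{-1}/e),
$$
where $K$ is totally positive and the parameters are nonnegative and summable (Theorem \ref{thmseries}). The second is to find the indecomposable characters of $\cH_\infty(q)$, that is, the minimal boundary of the modular branching graph. They are indexed by the same parameters $\ga$ and $\al_{m,r}$, suitably normalised (Theorem \ref{thmchar}).

Our main tool resembles the idea behind Gerber's construction of the Heisenberg crystal \cite[Section 4]{Gerber}, which builds on \cite{LT,Iijima}: for asymptotic charges, a Schur function in the bosons sends a canonical basis vector to a canonical basis vector. The tool, which we use to transport positivity, is the formula of Leclerc--Miyachi and Chuang--Tan \cite{LM,CT}. It converts positivity on the canonical basis into ordinary Schur positivity for certain auxiliary series, and complex analysis then recovers $F$ from these series. In particular, only a small explicit part of the canonical basis is ever used.

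\medskip

The paper is organised as follows. Section \ref{secfock} recalls the two canonical bases and their properties. In Section \ref{secpos}, we define positive series and construct the basic examples. Section \ref{secasym} contains the reduction to total positivity. The classification is proved in Section \ref{secclass}. We apply it to the Hecke algebra in Section \ref{sechecke}, which ends with comparisons and examples. Two facts from complex analysis are given in the appendix.

\section{The Fock space at a root of unity}\label{secfock}

Throughout, $e\geq2$ is an integer, $\eta=\exp(\pi\sqrt{-1}/e)$ and $\zeta=\eta^2$.

\subsection{Symmetric functions and specialisations}

Let $\La$ be the $\R$-algebra of symmetric functions in $x_1,x_2,\dots$, with its usual scalar product and its elements $h_n$, $p_n$, $s_\nu$ \cite{Macdonald}. The boson-fermion correspondence identifies $\La$ with the level one Fock space, the $s_\nu$ being the standard basis. We write $\nu'$ for the conjugate of a partition $\nu$, and $c^\si_{\al\be}$ for the Littlewood--Richardson coefficients.

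By a \textit{series} we mean an element $F=\sum_nf_nz^n$ of $1+z\R[[z]]$. It defines a homomorphism $\phi_F:\La\to\R$ by $\phi_F(h_n)=f_n$, and every homomorphism arises in this way. Put
$$C_F=\prod_iF(x_i)=\sum_\nu\phi_F(s_\nu)\,s_\nu,$$
so that $\phi_F(u)=\langle C_F,u\rangle$ for $u\in\La$. We have $\log F=\sum_k\phi_F(p_k)z^k/k$, and for two series $F$ and $G$,
\begin{equation}\label{eqsuper}
\sum_{\al,\be}c^\si_{\al\be}\,\phi_F(s_\al)\,\phi_G(s_{\be'})=\phi_{F(z)/G(-z)}(s_\si).
\end{equation}
A series $K$ is \textit{totally positive} if $\phi_K(s_\si)\geq0$ for all partitions $\si$.

\begin{thm}[\cite{ASW,Edrei,Thoma}]\label{thmET}
A series $K$ is totally positive if and only if
$$K(t)=\exp(ct)\prod_{r\geq1}\frac{1+b_rt}{1-a_rt}\qquad\text{with }c,a_r,b_r\geq0\text{ and }\sum_r(a_r+b_r)<\infty.$$
\end{thm}

\subsection{Canonical bases}

For a partition $\nu$ of $n$, let $W(\nu)$ and $L(\nu)$ be the Weyl module and the simple module of the complex $\zeta$-Schur algebra of degree $n$, that is, of quantum $GL_N$ for any $N\geq n$ \cite{Donkin,Mathas}. The matrix $d_{\nu\la}=[W(\nu):L(\la)]$ is unitriangular for the dominance order. Let $L_\la\in\La$ be the character of $L(\la)$ and put
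$$P_\la=\sum_\nu d_{\nu\la}\,s_\nu.$$
Since $s_\nu=\sum_\la d_{\nu\la}L_\la$, the bases $(L_\la)$ and $(P_\la)$ are dual to each other. Up to conjugation of partitions, they are the two canonical bases of the Fock space \cite{LT}, evaluated at $1$ \cite{VV}.

A partition $\la$ is \textit{restricted} if $\la_r-\la_{r+1}<e$ for all $r$. Every partition can be written uniquely as $\la+e\si=(\la_r+e\si_r)_r$ with $\la$ restricted. We use the following standard facts.

\begin{enumerate}
\item[(F1)] The functions $s_\nu$ and $L_\la L_\mu$ are nonnegative combinations of the $L$'s, being characters of modules. Restricting simple modules to a Levi subgroup shows dually that $P_\la P_\mu$ is a nonnegative combination of the $P$'s.
\item[(F2)] For $\la$ restricted, $L_{\la+e\si}=L_\la\cdot s_\si(x_1^e,x_2^e,\dots)$. This is the tensor product theorem \cite[Section 3.2]{Donkin}. In the Fock space, it describes the action of the Schur functions in the bosons \cite{LT}.
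\item[(F3)] The polynomial $\sum_\nu d_{\nu\la}s_{\nu'}(y_1,\dots,y_m)$ is zero if $\la_1>m$. Otherwise it is the character of the indecomposable tilting module of quantum $GL_m$ with highest weight $\la'$ \cite[Section 4.2]{Donkin}.
\item[(F4)] Let $m<e$. The character of an indecomposable tilting module of quantum $GL_m$ with highest weight $\mu$ is positive at $(\eta^{m-1},\eta^{m-3},\dots,\eta^{1-m})$ if $\mu_1-\mu_m\leq e-m$, and vanishes there otherwise. See \cite{AP} or \cite[Section 3.3]{BK}.
\end{enumerate}

Let $\cJ$ be the ideal of $\La$ generated by $p_e,p_{2e},\dots$, and let $\La^{(e)}=\R[p_k\,;\,e\nmid k]$.

\begin{lem}\label{lemideal}
The $L_\la$ with $\la$ not restricted form a basis of $\cJ$. The $P_\la$ with $\la$ restricted form a basis of $\La^{(e)}$.
\end{lem}

\begin{proof}
The functions $s_\si(x_1^e,x_2^e,\dots)$ with $\si\neq\emptyset$ span the augmentation ideal of $\R[p_e,p_{2e},\dots]$, so the first claim follows from (F2). The second follows by duality, since $\La^{(e)}$ is the orthogonal of $\cJ$.
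\end{proof}

\section{Positive series}\label{secpos}

\subsection{Definition and first properties}

By duality, $C_F=\sum_\la\phi_F(P_\la)L_\la$ for every series $F$.

\begin{defi}
A series $F$ is \textit{$e$-positive} if $\phi_F(P_\la)\geq0$ for all $\la$. It is \textit{weakly $e$-positive} if this holds for all restricted $\la$.
\end{defi}

\begin{lem}\label{lembasic}\
\begin{enumerate}
\item Both classes of series are stable under products, coefficientwise limits, and substitutions $z\mapsto\al z$ with $\al\geq0$.
\item Multiplication by an arbitrary series in $z^e$ preserves weak $e$-positivity.
\item Let $\ka$ be a partition. If $F$ is $e$-positive, then $\langle s_\ka C_F,P_\la\rangle\geq0$ for all $\la$. If $F$ is weakly $e$-positive, this holds for all restricted $\la$.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma \ref{lemideal}, $F$ is weakly $e$-positive if and only if each homogeneous component of $C_F$ is a nonnegative combination of the $L_\la$ modulo the ideal $\cJ$. The claim on products and (3) now follow from (F1) and $C_{FG}=C_FC_G$. The rest of (1) holds because $\phi_F(P_\la)$ is a weighted homogeneous polynomial in the $f_n$. Finally, a series in $z^e$ does not change $\phi_F(p_k)$ for $e\nmid k$, which gives (2).
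\end{proof}

\subsection{A family of positive series}

For $1\leq m\leq e$, define the real polynomial
$$V_m(z)=\prod_{j=1}^m\bigl(1+\eta^{m+1-2j}z\bigr)=1+[m]z+\cdots,\qquad [m]=\frac{\sin(\pi m/e)}{\sin(\pi/e)}.$$
Thus $V_1=1+z$, $V_{e-1}=1+z+\dots+z^{e-1}$ and $V_e=1+z^e$.

\begin{defi}
A \textit{parameter} $\om$ consists of a real number $\ga\geq0$ and, for each $1\leq m\leq e-1$, a summable sequence $\al_{m,1}\geq\al_{m,2}\geq\dots\geq0$. We attach to it the entire function
$$F_\om(z)=\exp(\ga z)\prod_{m=1}^{e-1}\prod_{r\geq1}V_m(\al_{m,r}z).$$
\end{defi}

\begin{prop}\label{propsuff}
For every parameter $\om$ and every totally positive $K$, the series $F_\om(z)K(z^e)$ is $e$-positive.
\end{prop}

\begin{proof}
By Lemma \ref{lembasic}(1), it is enough to treat $\exp(z)$, $V_m(z)$ and $K(z^e)$. For the first, $C_F=\sum_np_1^n/n!$ and we apply (F1). For the second, the dual Cauchy identity gives $\phi_{V_m}(s_\nu)=s_{\nu'}(\eta^{m-1},\dots,\eta^{1-m})$, so $\phi_{V_m}(P_\la)\geq0$ by (F3) and (F4). For the third, (F2) gives $\prod_iK(x_i^e)=\sum_\si\phi_K(s_\si)L_{e\si}$.
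\end{proof}

\section{Asymptotic cores and Schur functions}\label{secasym}

\subsection{Action of the Schur functions}

We use the abacus with $e$ runners, in which position $en+i$ lies in row $n\geq0$ of runner $i\in\{0,\dots,e-1\}$. Fix $w\geq1$ and put $b_i=(i+1)w$. For an $e$-tuple of partitions $\bnu=(\nu^0,\dots,\nu^{e-1})$ of total size at most $w$, consider the set of beads
$$X(\bnu)=\{\,e(\nu^i_r+b_i-r)+i\ ;\ 0\leq i\leq e-1,\ 1\leq r\leq b_i\,\}.$$
Let $\ka(\bnu)$ be the partition with set of $\be$-numbers $X(\bnu)$. When all the $\nu^i$ are empty, we write $Y$ for $X(\bnu)$ and $\ka$ for $\ka(\bnu)$. Then $\ka$ is an $e$-core, known as a Rouquier core, and $\ka(\bnu)$ has $e$-core $\ka$ and $e$-quotient $\bnu$. The $e$-charge $(b_0,\dots,b_{e-1})$ is asymptotic for $\bnu$ in the sense of \cite{Gerber}.

The next theorem is a special case of the formula for the decomposition numbers of Rouquier blocks. It is due to Leclerc and Miyachi \cite{LM} and, for the Hecke algebra, to Chuang and Tan \cite{CT}; see also \cite{JLM}. We state it for the matrix $d_{\nu\la}$, whose labels are conjugate to those of \cite{LM,CT}.

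\begin{thm}\label{thmrock}
Let $\si$ be a partition of $w$ and let $\la=\ka(\emptyset,\dots,\si,\dots,\emptyset)$, with $\si$ on runner $i$. If $i=e-1$, then $P_\la=s_\la$. If $i\leq e-2$, then
$$P_\la=\sum_{\al,\be}c^\si_{\al\be}\,s_{\ka(\emptyset,\dots,\al,\be',\dots,\emptyset)},$$
with $\al$ on runner $i$ and $\be'$ on runner $i+1$.
\end{thm}

In other words, if $p_k^{(i)}$ is the boson of runner $i$ and $p_k^{(e)}=0$, then $P_\la$ is obtained by applying to the core the Schur function $s_\si$ in the bosons $p_k^{(i)}+(-1)^{k-1}p_k^{(i+1)}$.

\begin{rem}\label{remrestr}
For $i\leq e-2$, the partition $\la$ is restricted. Indeed, the last bead lies on runner $e-1$, and this runner has no gap before it. So no bead is preceded by $e$ consecutive gaps.
\end{rem}

\subsection{Minors of the Toeplitz matrix}

Let $F=\sum_nf_nz^n$ be a series, with $f_n=0$ for $n<0$. As in the theory of total positivity for loop groups \cite{LP}, we fold its Toeplitz matrix into the $e\times e$ matrix $g(t)$ with entries
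$$g_{ij}(t)=\sum_{n\geq0}f_{en+i-j}\,t^n\qquad(0\leq i,j\leq e-1).$$
These depend only on $i-j$. Let $\De_m(t)=\De_m^F(t)$ be the principal minor of $g$ on any $m$ consecutive indices, with $\De_0=1$. It has constant term $1$, since $g(0)$ is lower unitriangular.

For $a\in\Z/e\Z$ and $J\subseteq\Z/e\Z$, write $F_a(z)=F(\zeta^az)$ and $F_J=\prod_{a\in J}F_a$.

\begin{lem}\label{lemminor}
There are constants $c_J>0$, independent of $F$, such that
$$\De_m(z^e)=\sum_{|J|=m}c_JF_J(z).$$
In particular, $\De_1(z^e)=\frac1e\sum_aF_a(z)$ and $\De_e(z^e)=\prod_aF_a(z)$.
\end{lem}

\begin{proof}
We have $z^{i-j}g_{ij}(z^e)=\frac1e\sum_a\zeta^{-ai}F_a(z)\zeta^{aj}$. By the Cauchy--Binet formula and the Vandermonde determinant, the identity holds with $c_J=e^{-m}\prod_{\{a,b\}\subseteq J}|\zeta^a-\zeta^b|^2$.
\end{proof}

\begin{prop}\label{propfactor}
For $0\leq i\leq e-1$, put $D_i=\De_{e-i}/\De_{e-i-1}$ and $\delta_i(t)=D_i((-1)^{e-1-i}t)$. For every $\bnu$ of total size $w$,
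$$\phi_F(s_{\ka(\bnu)/\ka})=\prod_{i=0}^{e-1}\phi_{\delta_i}(s_{\nu^i}).$$
\end{prop}

\begin{proof}
To an $e\times e$ matrix $M$ over $\R[[t]]$, attach the infinite matrix $\widehat M$ whose entry in position $(en+i,en'+j)$ is the coefficient of $t^{n-n'}$ in $M_{ij}$. This map is multiplicative, and $\widehat g=(f_{x-y})_{x,y\geq0}$. Write $X=X(\bnu)$, and denote by $\widehat M[X,Y]$ the minor with rows $X$ and columns $Y$, both in increasing order. By the Jacobi--Trudi formula, $\phi_F(s_{\ka(\bnu)/\ka})=\widehat g[X,Y]$.

The $\De_m$ are invertible, so Gaussian elimination gives $g=U^+DU^-$, where $U^+$ is upper unitriangular, $U^-$ is lower unitriangular and $D=\operatorname{diag}(D_0,\dots,D_{e-1})$. By uniqueness of this factorisation at $t=0$, we have $U^+(0)=D(0)=1$. Hence $\widehat U^+$, $\widehat D$ and $\widehat U^-$ are all lower unitriangular. The Cauchy--Binet formula reads
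$$\widehat g[X,Y]=\sum_{X',X''}\widehat U^+[X,X']\ \widehat D[X',X'']\ \widehat U^-[X'',Y].$$
Consider a nonzero term. By triangularity, the sum of the elements of $X''$ is at most that of $X$, which exceeds that of $Y$ by $ew$.

Since $\widehat U^-[X'',Y]\neq0$, there is a bijection $Y\to X''$ under which each bead is either fixed or moved forward to a runner of larger index. No bead moves by more than $ew$ positions. So a bead leaving runner $j$ for runner $i>j$ arrives in a row at most $(b_j-1)+(w-1)<b_i$, which is a position of $Y$. Thus $X''=Y$.

Next, $\widehat D$ preserves the runners, so $X'$ has $b_i$ beads on runner $i$, as does $X$. Since $\widehat U^+[X,X']\neq0$, there is a bijection $X'\to X$ under which each bead is either fixed or moved to a runner of smaller index. Comparing the sums of the runner indices, we see that no bead moves, so $X'=X$. Therefore $\widehat g[X,Y]=\widehat D[X,Y]$.

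If rows and columns are sorted by runner, this last minor becomes block diagonal, with determinant $\prod_i\phi_{D_i}(s_{\nu^i})$. The sign of the sorting is computed by counting the pairs of beads $x<y$ with $x$ on a runner of larger index than $y$. Let $y$ be a bead in row $n$ of runner $i$, and let $j>i$. Then $n\leq b_i-1+|\nu^i|<b_j-|\nu^j|$, so runner $j$ is full in rows $0,\dots,n-1$ and contributes exactly $n$ pairs. Hence the counts for $X$ and $Y$ differ by $\sum_i(e-1-i)|\nu^i|$. This sign is absorbed by replacing $D_i$ with $\delta_i$.
\end{proof}

\begin{exa}
Take $e=2$ and $w=1$, so that $Y=\{0,1,3\}$ and $\ka=(1)$. Then $\delta_1=1+f_2t+\cdots$ and $\delta_0=1+(f_1^2-f_2)t+\cdots$. The two linear coefficients are the values of $\phi_F$ on $s_{(3)/(1)}$ and $s_{(1^3)/(1)}$.
\end{exa}

\subsection{Reduction to total positivity}

For $1\leq m\leq e-1$, put $R_m=\De_{m-1}\De_{m+1}/\De_m^2$.

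\begin{thm}\label{thmreduc}\
\begin{enumerate}
\item If $F$ is weakly $e$-positive, then $R_m((-1)^mt)$ is totally positive for $1\leq m\leq e-1$.
\item If $F$ is $e$-positive, then $\De_1(t)$ is totally positive as well.
\end{enumerate}
\end{thm}

\begin{proof}
Let $\si$ be a nonempty partition. Take $w=|\si|$ and $i=e-1-m$, and let $\la$ be as in Theorem \ref{thmrock}. We have $\langle s_\ka C_F,s_\nu\rangle=\phi_F(s_{\nu/\ka})$ for all $\nu$. So Theorem \ref{thmrock}, Proposition \ref{propfactor} and \eqref{eqsuper} give
$$\langle s_\ka C_F,P_\la\rangle=\sum_{\al,\be}c^\si_{\al\be}\,\phi_{\delta_i}(s_\al)\,\phi_{\delta_{i+1}}(s_{\be'})=\phi_G(s_\si),\qquad G(t)=\frac{\delta_i(t)}{\delta_{i+1}(-t)}=R_m((-1)^mt).$$
The left-hand side is nonnegative by Remark \ref{remrestr} and Lemma \ref{lembasic}(3). The series $G$ does not depend on $w$, so this proves (1). For (2), take $i=e-1$. The same pairing is then $\phi_{\delta_{e-1}}(s_\si)$, and $\delta_{e-1}=\De_1$.
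\end{proof}

\section{Explicit description of the positive series}\label{secclass}

\subsection{The classification}

We can now state the converse of Proposition \ref{propsuff}.

\begin{thm}\label{thmseries}
Let $F$ be a series.
\begin{enumerate}
\item $F$ is weakly $e$-positive if and only if $F(z)=F_\om(z)K(z^e)$ for a parameter $\om$ and a series $K$. The pair $(\om,K)$ is then unique.
\item $F$ is $e$-positive if and only if, in addition, $K$ is totally positive.
\end{enumerate}
\end{thm}

The conditions are sufficient by Proposition \ref{propsuff} and Lemma \ref{lembasic}(2).

\subsection{Proof of Theorem \ref{thmseries}(1)}

The ratio
$$\Theta_F(z)=\frac{F(\eta z)}{F(\eta^{-1}z)}$$
determines $F$ up to a series in $z^e$. We first extend it to a meromorphic function, then bound it in the upper half-plane, and finally read $\om$ from its zeros. Both of the first two steps apply Theorem \ref{thmreduc} to products of $F$ with other positive series.

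Let $\Sigma=\{z\in\C\,;\,z^e\in\R\}$, a union of $2e$ rays. Let $\cO$ be the ring of meromorphic functions on $\C$ whose poles lie in $\Sigma$. We regard it as a subring of $\C((z))$ by expanding at $0$. The definition of the $R_k$ gives
$$\De_m^e\,\De_e^{-m}=\prod_{k=1}^{e-1}R_k^{-\min(k,m)(e-\max(k,m))}.$$
Hence, by Theorems \ref{thmreduc}(1) and \ref{thmET}, every weakly $e$-positive series $G$ satisfies
\begin{equation}\label{equnit}
\De_m^G(z^e)^e\,\De_e^G(z^e)^{-m}\in\cO^\times\qquad(1\leq m\leq e-1).
\end{equation}

Now let $F$ be weakly $e$-positive. Dividing it by $\De_e(z^e)^{1/e}$ changes neither this property nor $\Theta_F$. So we assume in this subsection that $\prod_aF_a=1$.

\begin{prop}\label{propmero}
The series $F_a^e$ and $F_a/F_b$ are units of $\cO$. In particular, $\Theta_F\in\cO^\times$.
\end{prop}

\begin{proof}
For $\be_1,\dots,\be_{e-1}>0$, write $\prod_r(1+\be_rz)=\sum_{k=0}^{e-1}u_kz^k$, so that $u_0=1$. The points $(u_1,\dots,u_{e-1})$ obtained in this way fill a subset of $\R^{e-1}$ with nonempty interior. The series $G=F\prod_r(1+\be_rz)$ is weakly $e$-positive. By Lemma \ref{lemminor}, $\De_e^G$ is a polynomial and
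$$\De_1^G(z^e)=\sum_{k=0}^{e-1}u_kZ_k,\qquad\text{where }Z_k=\frac{z^k}{e}\sum_a\zeta^{ak}F_a.$$
By \eqref{equnit}, we have $(\sum_ku_kZ_k)^e\in\cO$. This expression is a polynomial in $u_1,\dots,u_{e-1}$, and its image in the vector space $\C((z))/\cO$ vanishes on an open set. So all its coefficients lie in $\cO$. That is, every monomial of degree $e$ in $Z_0,\dots,Z_{e-1}$ lies in $\cO$.

Since $F_a=\sum_k\zeta^{-ak}z^{-k}Z_k$ and $z^{-1}\in\cO$, every monomial of degree $e$ in the $F_a$ lies in $\cO$. This applies to $F_a^e$ and to $F_a/F_b=F_a\prod_{c\neq b}F_c$. The latter has inverse $F_b/F_a$, and the former is a unit because $\prod_aF_a^e=1$. Finally, $\Theta_F(\eta z)=F_1/F_0$ and $\eta\Sigma=\Sigma$.
\end{proof}

\begin{prop}\label{propbound}
We have $|\Theta_F|\leq1$ in the upper half-plane.
\end{prop}

\begin{proof}
We have $f_1=\phi_F(P_{(1)})\geq0$. Multiplying $F$ by $\exp(\varepsilon z)$ with $\varepsilon>0$ preserves our hypotheses and multiplies $\Theta_F$ by $\exp(\varepsilon(\eta-\eta^{-1})z)$. As we can let $\varepsilon$ tend to $0$ afterwards, we may assume $f_1>0$.

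Let $S$ be a connected component of $\C\setminus\Sigma$, which is an open sector. By Proposition \ref{propmero}, each $F_a$ converges near $0$ and continues to a holomorphic function on $S$ without zeros. The numbers $\Re(\zeta^az)$ are pairwise distinct for $z\in S$. So we can list the residues as $a_1,\dots,a_e$ in such a way that
$$\Re(\zeta^{a_1}z)>\dots>\Re(\zeta^{a_e}z)\qquad\text{for all }z\in S.$$
Since $|F_a(z)|=1+f_1\Re(\zeta^az)+O(|z|^2)$, there is a point of $S$ at which $|F_{a_1}|>\dots>|F_{a_e}|$.

Fix $1\leq m\leq e-1$ and put $I=\{a_1,\dots,a_m\}$. At this point, $|F_J/F_I|<1$ for every other subset $J$ of size $m$. For each $N\geq1$, the series $F^N$ is weakly $e$-positive and $\De_e^{F^N}=1$. By \eqref{equnit} and Lemma \ref{lemminor}, the function $\sum_{|J|=m}c_J(F_J/F_I)^N$ has no zero in $S$. Lemma \ref{lemdominant} then gives $|F_J|\leq|F_I|$ throughout $S$. Taking $J=\{a_1,\dots,a_{m-1},a_{m+1}\}$ and letting $m$ vary, we get
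$$|F_{a_1}|\geq\dots\geq|F_{a_e}|\qquad\text{on }S.$$

Now let $z\notin\Sigma$ with $\Im z>0$, and take for $S$ the sector containing $\eta^{-1}z$. We have $\Re(\eta z)<\Re(\eta^{-1}z)$, so the residue $0$ comes before the residue $1$ in the list. Hence $|\Theta_F(z)|=|(F_1/F_0)(\eta^{-1}z)|\leq1$. The bound extends to the points of $\Sigma$ because $\Theta_F$ is meromorphic.
\end{proof}

We can now conclude. As $F$ has real coefficients, $\Theta_F(z)\overline{\Theta_F(\bar z)}=1$, so $|\Theta_F|=1$ on $\R$. By Proposition \ref{propmero}, each zero of $\Theta_F$ in the upper half-plane has the form $\eta^{e-m}/\al$ with $1\leq m\leq e-1$ and $\al>0$. By Proposition \ref{propbound} and Lemma \ref{leminner}, there is therefore a unique parameter $\om$ such that
$$\Theta_F(z)=\exp\bigl(\ga(\eta-\eta^{-1})z\bigr)\prod_{m,r}\frac{1+\eta^{m}\al_{m,r}z}{1+\eta^{-m}\al_{m,r}z}.$$
On the other hand, the product $V_m(\eta z)/V_m(\eta^{-1}z)$ telescopes to $(1+\eta^mz)/(1+\eta^{-m}z)$. So the right-hand side is $\Theta_{F_\om}$. Thus $F/F_\om$ is invariant under $z\mapsto\zeta z$, and is a series in $z^e$. The pair $(\om,K)$ is unique because $\Theta_F$ determines $\om$. \qed

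\subsection{Proof of Theorem \ref{thmseries}(2)}

Suppose that $F=F_\om(z)K(z^e)$ is $e$-positive. For $s\geq0$, let $A_s$ and $B_s$ be the minors $\De_1$ of the $e$-positive series $F\exp(sz)$ and $F_\om\exp(sz)$. Both are totally positive by Theorem \ref{thmreduc}(2), and $A_s=KB_s$. In particular, $K$ is meromorphic on $\C$.

We have $|F_\om(z)|\leq\exp(C|z|)$ for some constant $C$. So $B_0$ is entire and $|B_0(t)|\leq\exp(C|t|^{1/e})$. By Theorem \ref{thmET}, this forces
$$B_0(t)=\prod_r(1+b_rt)\qquad\text{with }b_r\geq0.$$

We claim that $K$ is holomorphic at every $t_0<0$. Put $z_0=\eta|t_0|^{1/e}$, so that $z_0^e=t_0$. For $m\leq e-1$, the zeros of $V_m$ satisfy $|\arg z|\geq2\pi/e$, hence $F_\om(z_0)\neq0$. It follows that
$$s\longmapsto B_s(t_0)=\frac1e\sum_aF_\om(\zeta^az_0)\exp(s\zeta^az_0)$$
does not vanish identically on $[0,\infty)$, the exponentials being linearly independent. Choose $s$ with $B_s(t_0)\neq0$. Since $A_s$ has no pole on the negative axis, $K=A_s/B_s$ is holomorphic at $t_0$, as claimed.

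Consequently, in $K=A_0/B_0$ every factor of $B_0$ cancels against a factor of the numerator of $A_0$. What remains has the form given in Theorem \ref{thmET}. \qed

\section{Characters of the infinite Hecke algebra}\label{sechecke}

\subsection{The boundary of the branching graph}

Let $\cH_n$ be the complex Hecke algebra of the symmetric group of degree $n$, with generators $T_1,\dots,T_{n-1}$ satisfying $(T_i-\zeta)(T_i+1)=0$. Put $\cH_\infty=\bigcup_n\cH_n$. The simple $\cH_n$-modules $D^\la$ are indexed by the restricted partitions of $n$, and the multiplicity of $D^\la$ in the Specht module $S^\nu$ is $d_{\nu\la}$ \cite{Mathas}. Let $\psi^\la$ and $\chi^\nu$ be the characters of $D^\la$ and $S^\nu$.

\begin{defi}
A \textit{character} of $\cH_\infty$ is a linear form $\tau$ with $\tau(1)=1$ whose restriction to each $\cH_n$ is a nonnegative combination of the $\psi^\la$. It is \textit{indecomposable} if it is an extreme point of the convex set of characters.
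\end{defi}

For $q>0$, the same definition gives the positive traces studied in \cite{VK}. The coefficients of the $\psi^\la$ form a nonnegative harmonic function on the graph with edge multiplicities $[\operatorname{Res}D^\mu:D^\la]$. So the indecomposable characters are the points of the minimal boundary of this graph.

For $h\in\cH_n$, put
$$\Fr_n(h)=\sum_\nu\chi^\nu(h)s_\nu=\sum_{\la\text{ restricted}}\psi^\la(h)P_\la.$$
The branching rule for Specht modules gives $\Fr_{n+1}(h)=p_1\Fr_n(h)$. Let $\Omega$ be the set of parameters $\om$ such that
$$\ga+\sum_{m,r}[m]\,\al_{m,r}=1,$$
with the topology of pointwise convergence of the $\al_{m,r}$. It is compact. For $\om\in\Omega$ we have $\phi_{F_\om}(p_1)=1$. By Proposition \ref{propsuff}, the forms $\phi_{F_\om}\circ\Fr_n$ therefore define a character $\tau_\om$ of $\cH_\infty$.

\begin{thm}\label{thmchar}\
\begin{enumerate}
\item The map $\om\mapsto\tau_\om$ is a homeomorphism from $\Omega$ onto the set of indecomposable characters of $\cH_\infty$.
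\item Every character equals $\int_\Omega\tau_\om\,dM(\om)$ for a unique Borel probability measure $M$.
\item The values $t_k=\tau_\om(T_1T_2\cdots T_{k-1})$ are given by
$$1+(\zeta-1)\sum_{k\geq1}t_kz^k=\exp\bigl((\zeta-1)\ga z\bigr)\prod_{m=1}^{e-1}\prod_{r\geq1}\frac{1+\eta^{1+m}\al_{m,r}z}{1+\eta^{1-m}\al_{m,r}z}.$$
\end{enumerate}
\end{thm}

\begin{proof}
Let $\mathcal C\subset\La^{(e)}$ be the cone spanned by the $P_\la$ with $\la$ restricted. It is stable under products, by (F1) and Lemma \ref{lemideal}. The $\psi^\la$ are linearly independent, so the image of $\Fr_n$ is the complex span of the $P_\la$ with $\la$ a restricted partition of $n$. Hence the formula $\tau=\phi\circ\Fr_n$ identifies characters with the linear forms $\phi:\La^{(e)}\to\R$ such that
$$\phi(\mathcal C)\subseteq[0,\infty),\qquad\phi(p_1u)=\phi(u)\ \text{ for all }u,\qquad\phi(1)=1.$$
We have $p_1^n=\Fr_n(1)=\sum_\la\dim(D^\la)P_\la$. So a form satisfying the first two conditions has $0\leq\phi(P_\la)\leq\phi(1)$. In particular, the set of characters is compact.

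We recall the Kerov--Vershik argument that an extreme $\phi$ is multiplicative \cite{Kerov}. For $\la$ a restricted partition of $n$, both $P_\la$ and $p_1^n-P_\la$ lie in $\mathcal C$. So
$$\phi(u)=\phi(P_\la u)+\phi((p_1^n-P_\la)u)$$
writes $\phi$ as a sum of two forms satisfying the first two conditions. By extremality, the first summand is proportional to $\phi$. Evaluating at $1$ gives $\phi(P_\la u)=\phi(P_\la)\phi(u)$.

An extreme $\phi$ is thus the restriction of some $\phi_F$, with $F$ weakly $e$-positive and $f_1=1$. By Theorem \ref{thmseries}(1), the corresponding character is $\tau_\om$ for a unique $\om\in\Omega$. The same theorem shows that $\om\mapsto\tau_\om$ is injective on $\Omega$. This map is continuous, since $\al_{m,r}\leq1/r$ and
$$\phi_{F_\om}(p_k)=(-1)^{k-1}\sum_{m,r}\frac{\sin(\pi km/e)}{\sin(\pi k/e)}\,\al_{m,r}^k\qquad(k\geq2,\ e\nmid k).$$

The $\tau_\om$ therefore form a compact set containing all extreme points, and the Krein--Milman theorem gives the existence of $M$ in (2). The functions $\om\mapsto\phi_{F_\om}(u)$, for $u\in\La^{(e)}$, form a unital algebra separating the points of $\Omega$. So $M$ is unique by the Stone--Weierstrass theorem. This uniqueness shows in turn that every $\tau_\om$ is extreme, which proves (1).

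Finally, the Frobenius formula for the Hecke algebra \cite{Ram} states that
$$1+(\zeta-1)\sum_{k\geq1}\Fr_k(T_1\cdots T_{k-1})z^k=\prod_i\frac{1-x_iz}{1-\zeta x_iz}.$$
Applying $\phi_{F_\om}$ to the right-hand side gives $F_\om(\zeta z)/F_\om(z)$, which is the product in (3).
\end{proof}

\subsection{Relations with other results}

The decomposition numbers depend only on $e$, so parts (1) and (2) of Theorem \ref{thmchar} hold for every primitive $e$-th root of unity. For all other nonzero complex values of $q$, the algebras are semisimple and Thoma's theorem applies. The characters of $\cH_\infty(q)$ are thus known for every $q\in\C^\times$. We do not treat symmetric groups in positive characteristic, where the decomposition numbers are different.

The traces of Vershik and Kerov \cite{VK} can be specialised at $q=\zeta$. Their series are products of an exponential and of factors
$$1+\be z=V_1(\be z)\qquad\text{and}\qquad\frac1{1-\al z}=\frac{V_{e-1}(\al z)}{1-\al^ez^e}.$$
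So they account exactly for the parameters supported on $m=1$ and $m=e-1$. For $e=2$, the two Thoma sequences merge into a single one. For $e=3$, the boundary is Thoma's simplex, although the graph is not the Young graph. For $e\geq4$, there are $e-3$ further sequences. Wenzl's Markov traces \cite{Wenzl} correspond to the $e-1$ series $V_m(z/[m])$.

\subsection{Examples}

\begin{exa}
Let $e=4$. The polynomial $V_2=1+\sqrt2z+z^2$ has nonreal zeros, so it is not totally positive. Indeed, the component of degree $4$ of $C_{V_2}$ is $s_{(2,2)}+s_{(2,1,1)}-s_{(1^4)}$. This equals $L_{(2,2)}+L_{(2,1,1)}$, in agreement with Proposition \ref{propsuff}.
\end{exa}

\begin{exa}
Suppose that $F=F_\om(z)K(z^e)$ is an $e$-positive polynomial. Then $K$ has no pole, because $F_\om$ does not vanish on the positive axis. Hence only finitely many factors occur, and the exponential factors are trivial. So the $e$-positive polynomials are the finite products of the $V_m(\al z)$ with $1\leq m\leq e$ and $\al>0$. In particular, $1+az+z^2$ is $e$-positive if and only if
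$$a\geq2\qquad\text{or}\qquad a=2\cos(\pi/e).$$
The isolated value gives the Jones trace. Compare with the Temperley--Lieb classification of \cite{Moore}.
\end{exa}

\appendix

\section{Two facts from complex analysis}

The first fact is a form of the principle that zeros of sums of powers accumulate where two dominant terms have equal modulus; see \cite{Sokal} and the work of Beraha, Kahane and Weiss discussed there.

\begin{lem}\label{lemdominant}
Let $G_0=1,G_1,\dots,G_n$ be holomorphic functions on a connected open set $S\subseteq\C$, and let $c_0,\dots,c_n>0$. Suppose that $\sum_jc_jG_j^N$ has no zero in $S$ for any $N\geq1$, and that $|G_1|,\dots,|G_n|<1$ at some point of $S$. Then $|G_j|\leq1$ on $S$ for all $j$.
\end{lem}

\begin{proof}
The functions $v_N=\frac1N\log|\sum_jc_jG_j^N|$ are harmonic on $S$ and locally uniformly bounded above. They tend to $0$ on a small disc. By Harnack's theorem, every subsequence has a further subsequence converging locally uniformly to a harmonic function. This limit vanishes on the disc, hence on $S$. So $v_N\to0$ on $S$.

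For $z\in S$, the power series
$$\sum_{N\geq0}\Bigl(\sum_jc_jG_j(z)^N\Bigr)t^N=\sum_j\frac{c_j}{1-G_j(z)t}$$
therefore has radius of convergence $1$. Since the $c_j$ are positive, no poles cancel on the right-hand side. Hence $|G_j(z)|\leq1$.
\end{proof}

\begin{lem}\label{leminner}
Let $\Theta$ be meromorphic on $\C$, with $\Theta(0)=1$, $|\Theta|\leq1$ in the upper half-plane and $|\Theta|=1$ on $\R$. Suppose that its zeros $z_1,z_2,\dots$ in the upper half-plane, counted with multiplicity, satisfy $\Im z_r\geq\varepsilon|z_r|$ for some $\varepsilon>0$. Then $\sum_r|z_r|^{-1}<\infty$, and there is $c\geq0$ such that
$$\Theta(z)=\exp(\sqrt{-1}\,cz)\prod_r\frac{1-z/z_r}{1-z/\bar z_r}.$$
\end{lem}

\begin{proof}
The function $\Theta$ is inner. So it is the product of a constant, a Blaschke product and a singular inner function \cite[Chapter II]{Garnett}. As $\Theta$ is holomorphic across $\R$, the singular measure is concentrated at infinity, and the singular factor is $\exp(\sqrt{-1}\,cz)$ with $c\geq0$. The Blaschke condition $\sum_r\Im z_r/(1+|z_r|^2)<\infty$ and the hypothesis on the zeros give $\sum_r|z_r|^{-1}<\infty$. The displayed product thus converges absolutely, and the constant is fixed by $\Theta(0)=1$.
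\end{proof}

\end{document}
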